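# Spectral gap for random reversible circuits with arbitrary architecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of the spectral gap of random reversible circuits. These random walks on the alternating group of $\{0,1\}^n$ were introduced by Gowers in 1996, and each step applies a random permutation to the values of three wires. For uniformly placed gates, the gap is at most $3/n$, while the best lower bound valid for all moments was of order $n^{-3}$. We show that, for arbitrary rates on the triples of wires, the gap is comparable with the minimum cut of the weighted hypergraph, with universal constants. In particular, it is of order $1/n$ for uniformly placed gates and for nearest neighbor gates. The proof follows the scheme used by Sasada for energy exchange models: we compare the walk with a long-range heat-bath process, whose gap is reduced to a three-site computation. As corollaries, we obtain the exact order of the depth at which brickwork circuits become $k$-wise independent in multiplicative error, and $k$-wise independence after $O(nk)$ rounds for AES-like networks with a fixed S-box.

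## 1. Introduction

### 1.1. Background and model

Gowers [10] studied circuits of random reversible three-bit gates as a simple source of pseudorandom permutations. They have since become a standard model of a block cipher. The usual test of their quality is $k$-wise independence: the images of any $k$ distinct inputs should be distributed almost as under a uniform permutation.

The basic estimate needed for this is a lower bound on the spectral gap of the walk induced on $k$-tuples. A given wire is touched once every $n/3$ steps, so one cannot hope for more than order $1/n$. The lower bound has been improved several times [14, 3, 12, 7], but each of these bounds loses either a power of $n$ or a factor that grows with $k$. Our aim is to remove both losses, for every placement of the gates.

The model is as follows. Let $n\ge4$ and $\Omega=\mathbb F_2^n$, and call the coordinates *wires*. For a triple $S\subset[n]=\{1,\dots,n\}$, let $G_S\cong\mathrm{Sym}(8)$ be the group of permutations of $\Omega$ that apply a permutation of $\mathbb F_2^S$ to the wires in $S$ and leave the other wires unchanged. Its elements are called *gates*. Since $n\ge4$, all gates belong to $G=\mathrm{Alt}(\Omega)$.

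An *architecture* is a family $w=(w_S)$ of nonnegative rates indexed by the triples. At rate $w_S$, a uniform element of $G_S$ is appended to the circuit. The generator acts on functions $f:G\to\mathbb R$ by

$$
\mathcal Lf(g)=\sum_S w_S\,\frac1{|G_S|}\sum_{h\in G_S}\big[f(hg)-f(g)\big].\tag{1.1}
$$

The uniform measure on $G$ is reversible.

### 1.2. Notation and main result

Let $E_S$ denote the average over $G_S$ in (1.1), and put $D_S=1-E_S$. Both are orthogonal projections in $L^2(G)$. The Dirichlet form and the spectral gap are

$$
\mathcal D_w(f)=\sum_Sw_S\|D_Sf\|^2,\qquad
\lambda(w)=\inf\Big\{\frac{\mathcal D_w(f)}{\operatorname{Var}(f)}\ \Big|\ f\text{ nonconstant}\Big\}.
$$

For $k\le2^n-2$, the group $G$ acts transitively on the set $\Omega^{(k)}$ of $k$-tuples of distinct points. Let $\lambda_k(w)$ be the gap of the induced walk on $\Omega^{(k)}$. This walk is a projection of (1.1), so $\lambda(w)\le\lambda_k(w)$, with equality for $k=2^n-2$. Define the minimum cut

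$$
\kappa(w)=\min_{\emptyset\ne J\subsetneq[n]}\ \sum_{S:\ S\cap J\ne\emptyset,\ S\not\subset J}w_S .
$$

**Theorem 1.** *There is a universal constant $c>0$ such that, for all $n\ge4$, all architectures $w$ and all $2\le k\le2^n-2$,*

$$
c\,\kappa(w)\le\lambda(w)\le\lambda_k(w)\le\kappa(w).\tag{1.2}
$$

**Remark 1.1.** Gowers used the gates $x_i\mapsto x_i+h(x_j,x_l)$, with $h$ a uniform Boolean function of two bits. On each triple these gates form three groups which together generate $G_S$. By (2.1) below, the resulting Dirichlet form is comparable with $\mathcal D_w$. So the theorem covers his model as well, up to universal constants.

A random $g\in G$ is called *$\varepsilon$-approximately $k$-wise independent* if

$$
\Big|\,|\Omega^{(k)}|\,\mathbb P(gx=y)-1\Big|\le\varepsilon\qquad\text{for all }x,y\in\Omega^{(k)} .
$$

This multiplicative notion is stronger than closeness in total variation. Suppose that the transition operator of a random walk on $G$ has norm at most $\theta$ on functions of mean zero. Then the $L$-step transition probabilities on $\Omega^{(k)}$ differ from the uniform ones by at most $\theta^L$. Hence, after $L$ steps, we may take

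$$
\varepsilon=2^{nk}\theta^L.\tag{1.3}
$$

If $\sum_Sw_S=1$, then $1+\mathcal L$ is an average of projections, and $\theta=1-\lambda(w)$. The uniform distribution on all triples has $\kappa=3/n$. The uniform distribution on the triples $\{i,i+1,i+2\}$ has $\kappa=1/(n-2)$. This gives the following.

**Corollary 1.1.** *For uniformly placed gates, and for nearest neighbor gates on a line, the spectral gap is of order $1/n$, uniformly in $2\le k\le 2^n-2$. In both cases $O(n(nk+\log\varepsilon^{-1}))$ gates give an $\varepsilon$-approximately $k$-wise independent permutation.*

**Remark 1.2.** The upper bound in (1.2) comes from a test function. Let $J$ be a minimum cut, and let $f(x^1,\dots,x^k)$ be the indicator that $x^1$ and $x^2$ agree on $J$. This function is not constant. It is invariant under $G_S$ whenever $S\subset J$ or $S\cap J=\emptyset$. For the other triples, $\|D_Sf\|^2\le\operatorname{Var}(f)$. Hence $\lambda_k(w)\le\kappa(w)$.

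For uniformly placed gates, Gowers proved a gap inverse polynomial in $n$ and $k$. This was improved by Hoory et al. [14], and then to order $n^{-2}k^{-1}$ by Brodsky and Hoory [3]. He and O'Donnell [12] obtained $1/(n\tilde O(k))$, also for nearest neighbor gates. Using Kassabov's expanders [15], Chen et al. [7] proved a bound of order $n^{-3}$ for all $k$, and $n^{-1}/\mathrm{polylog}(n,k)$ for $k\le2^{\Theta(n)}$. To our knowledge, these are the best previous bounds on the gap. Gretta, He and Pelecanos [11] used a logarithmic Sobolev inequality to reach total variation distance $\varepsilon$ with $\tilde O(nk\log\varepsilon^{-1})$ gates for a range of $k$. We do not improve their bound for that weaker distance.

Our method is that of Sasada [21] for stochastic energy exchange models. There, the local process is compared with a long-range heat-bath process by a moving particle lemma. The square of the long-range generator is expanded over triples, as in Knabe [16] and Caputo [5], and the problem is reduced to showing that a three-site gap exceeds $1/3$. Our long-range process is an even version of the swap-or-not shuffle of Hoang, Morris and Rogaway [13], and its three-site gap is at least $1/2$.

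The closest earlier work is that of Baer and Haah [2], who proved the optimal gap for quantum circuits. They combine a Knabe bound for the Clifford group with Caputo's argument for random Pauli rotations. The affine group and the swap-or-not shuffle play the corresponding roles here. A Pauli rotation, however, is a Clifford conjugate of a single gate, while a typical swap-or-not move needs exponentially many gates. A comparison along paths is therefore of no use for this step.

The main new ingredient is Theorem 2, which bounds the cost of such a move by a constant. Its proof follows the spectral measure of a function under an abelian subgroup, a technique from the study of relative property (T) [4, 23, 15]. We show that a random quadratic substitution pushes this measure towards low polynomial degree. We have not tried to optimize the constants.

In Section 2, we introduce the reference processes and deduce Theorem 1 from two estimates. These are proved in Sections 3 and 4. Section 5 treats brickwork circuits and substitution–permutation networks. The three-site computation is in the Appendix.

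## 2. Proof of Theorem 1

Unless stated otherwise, $c$ and $C$ denote positive universal constants, which may change from line to line.

It is convenient to work in an arbitrary finite-dimensional unitary representation $\rho$ of $G$. For a subgroup $K$, put

$$
E_K=\frac1{|K|}\sum_{h\in K}\rho(h),\qquad D_K=1-E_K .
$$

We keep the notation $E_S$ and $D_S$ when $K=G_S$. Every irreducible representation occurs in $L^2(G)$. Hence $\lambda(w)$ is the best constant in $\lambda(w)\|D_Gf\|^2\le\mathcal D_w(f)$ over all $\rho$ and $f$.

Given $f$, write $\delta(g)=\|\rho(g)f-f\|$. Then

$$
\delta(gh)\le\delta(g)+\delta(h),\qquad\delta(g^{-1})=\delta(g),\qquad
\|D_Kf\|\le\max_{h\in K}\delta(h)\le2\|D_Kf\|.\tag{2.1}
$$

If the subgroups $K_1,\dots,K_r$ commute with one another, then so do their projections, and

$$
D_{K_1\cdots K_r}\le D_{K_1}+\dots+D_{K_r}.\tag{2.2}
$$

The first reference process is the circuit on a line with unit rates. Its Dirichlet form is

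$$
\mathcal D^*(f)=\sum_{i=1}^{n-2}\|D_{\{i,i+1,i+2\}}f\|^2,
$$

and we denote its gap by $\lambda^*(n)$. This gap does not depend on the order in which the wires are placed on the line.

**Proposition 2.1.** *For every architecture, $\lambda(w)\ge c\,\kappa(w)\lambda^*(n)$.*

*Proof.* First take a spanning tree on $[n]$, and for each edge $e$ choose a triple $S(e)\supset e$. We claim that

$$
\sum_e\|D_{S(e)}f\|^2\ge c\,\lambda^*(n)\|D_Gf\|^2.\tag{2.3}
$$

Follow a depth-first tour of the tree. List each vertex of even depth at its first visit and each vertex of odd depth at its last visit. This gives an ordering $v_1,\dots,v_n$ in which consecutive vertices are at most three steps of the tour apart, as in [22].

The part of the tour from $v_i$ to $v_{i+2}$ uses a set $F_i$ of at most six edges. The tour crosses each edge twice, so each edge belongs to at most four sets $F_i$. The triples $S(e)$, $e\in F_i$, form a connected family on at most 13 wires. Their gate groups contain the transpositions of wires inside each triple, and these generate all permutations of those wires. Conjugating by such a permutation, we can write every gate on $\{v_i,v_{i+1},v_{i+2}\}$ as a product of a bounded number of gates on the triples $S(e)$, $e\in F_i$. By (2.1),

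$$
\|D_{\{v_i,v_{i+1},v_{i+2}\}}f\|^2\le C\sum_{e\in F_i}\|D_{S(e)}f\|^2 .
$$

Summing over $i$ proves (2.3).

By homogeneity and continuity, we may assume that the rates are integers. Replace each triple $S$ by $w_S$ copies of the triangle on $S$. A triangle that crosses a cut has exactly two crossing edges, so the resulting multigraph is $2\kappa(w)$-edge-connected. By the theorem of Nash-Williams and Tutte [20], a $2r$-edge-connected multigraph contains $r$ edge-disjoint spanning trees. Apply (2.3) to $\kappa(w)$ such trees, taking for $S(e)$ the triple from which $e$ came. The left sides add up to at most $3\mathcal D_w(f)$. ∎

The second reference process is long-range. A nonzero $v\in\Omega$ splits $\Omega$ into the pairs $\{x,x+v\}$. Let $A_v\subset G$ be the abelian group of permutations that exchange the two points in an even number of these pairs and fix all other points. The process chooses $v$ uniformly and applies a uniform element of $A_v$. Its Dirichlet form is

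$$
\mathcal D_{\rm LR}(f)=\frac1{2^n-1}\sum_{v\ne0}\|D_{A_v}f\|^2,
$$

and we denote its gap by $\lambda_{\rm LR}(n)$. The next theorem takes the place of the moving particle lemma.

**Theorem 2.** *For all $n\ge4$, $v\ne0$ and $f$,*

$$
\|D_{A_v}f\|^2\le C\,\mathcal D^*(f).
$$

*In particular, $\lambda^*(n)\ge c\,\lambda_{\rm LR}(n)$.*

It is proved in Section 3. The long-range gap is bounded in Section 4.

**Theorem 3.** *We have $\lambda_{\rm LR}(n)>0$ for $n\ge4$, and $\lambda_{\rm LR}(n)>1/4$ for $n\ge6$.*

In this model a "site" is a direction $v$, and a three-site system consists of three directions with sum zero. Theorem 3 rests on the following estimate, which is proved in the Appendix.

**Lemma 2.1.** *Let $n\ge6$, and let $u,v$ be distinct and nonzero. Then the spectrum of $D_{A_u}+D_{A_v}+D_{A_{u+v}}$ is contained in $\{0\}\cup[3/2,3]$.*

*Proof of Theorem 1.* Theorem 3 gives $\inf_{n\ge4}\lambda_{\rm LR}(n)>0$. By Theorem 2, $\inf_{n\ge4}\lambda^*(n)>0$. Proposition 2.1 now gives the lower bound, and Remark 1.2 gives the upper bound. ∎

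## 3. Reduction to the long-range model

Fix $f$ and put $\eta=\mathcal D^*(f)^{1/2}$. We first bound the cost of affine maps. The angle estimate in the following proof is of the type used for Heisenberg groups in [8, 9].

**Lemma 3.1.** *Every invertible affine map $g$ of $\Omega$ satisfies $\delta(g)\le C\eta$.*

*Proof.* Cut the line into consecutive blocks $I_1,\dots,I_r$, each of size $3$, $4$ or $5$. An invertible affine map that involves only the wires of an interval $J$, with $3\le|J|\le10$, is a product of a bounded number of gates on consecutive triples in $J$. By (2.1), any group $K$ of such maps satisfies

$$
\|D_Kf\|^2\le C\sum_{\{i,i+1,i+2\}\subset J}\|D_{\{i,i+1,i+2\}}f\|^2.\tag{3.1}
$$

Together with (2.2), this gives $\delta(g)\le C\eta$ for all translations and all invertible block diagonal matrices.

For $j<r$, let $X_j$ be the group of matrices $1+A$ with $A$ supported in the block $I_j\times I_{j+1}$. These groups generate the group $U$ of block upper unitriangular matrices. Moreover, $X_j$ and $X_l$ commute when $|j-l|\ge2$.

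Consider an adjacent pair $X=X_j$, $Y=X_{j+1}$. For $1+A\in X$ and $1+B\in Y$,

$$
(1+A)(1+B)=(1+B)(1+A)(1+AB).
$$

The matrices $1+Z$, with $Z$ supported in $I_j\times I_{j+2}$, form an abelian group that commutes with $X$ and $Y$. On each of its joint eigenspaces,

$$
\rho(1+Z)=(-1)^{\operatorname{tr}(\Theta Z)}
$$

for some $I_{j+2}\times I_j$ matrix $\Theta$. If $\Theta=0$, then $E_X$ and $E_Y$ commute on this eigenspace, and $D_X+D_Y$ has spectrum in $\{0,1,2\}$.

Suppose that $\Theta\ne0$. If $B\Theta\ne0$, then $\rho(1+B)$ anticommutes with some $\rho(1+A)$, and so $E_X\rho(1+B)E_X=0$. The proportion of matrices $B$ with $B\Theta=0$ is at most $2^{-|I_{j+1}|}\le1/8$. Thus $\|E_XE_YE_X\|\le1/8$ on this eigenspace. With $\alpha=8^{-1/2}$, we obtain

$$
\|E_X+E_Y\|\le1+\|E_XE_Y\|\le1+\alpha,
$$

that is, $D_X+D_Y\ge1-\alpha$.

In both cases $(D_X+D_Y)^2\ge(1-\alpha)(D_X+D_Y)$, or equivalently

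$$
D_XD_Y+D_YD_X\ge-\alpha(D_X+D_Y).
$$

Put $H=\sum_jD_{X_j}$. Products of commuting projections are nonnegative, so

$$
H^2\ge(1-2\alpha)H\ge H/4 .
$$

The kernel of $H$ consists of the $U$-invariant vectors. By (3.1),

$$
\|D_Uf\|^2\le4\sum_j\|D_{X_j}f\|^2\le C\eta^2 .
$$

Every upper unitriangular matrix is an element of $U$ times a block diagonal matrix, and hence has $\delta\le C\eta$. Reversing the order of the wires gives the same bound for lower unitriangular matrices.

Finally, let $g\in GL_n(\mathbb F_2)$. For $j=1,\dots,n$ in turn, add a later row to row $j$ if necessary, so that the leading principal minor of order $j$ becomes nonzero. This is possible because the first $j$ columns have rank $j$. The resulting matrix has an $LU$ factorization, and over $\mathbb F_2$ both factors are unitriangular. So $g$ is a product of three unitriangular matrices, and (2.1) completes the proof. ∎

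The Toffoli gate $x_3\mapsto x_3+x_1x_2$ has $\delta\le2\eta$. Therefore

$$
\delta(g)\le C\eta\quad\text{if $g$ is affine or an affine conjugate of the Toffoli gate.}\tag{3.2}
$$

Put $m=n-1$, and write the points of $\Omega$ as $(y,z)\in\mathbb F_2^m\times\mathbb F_2$. Let $\mathcal P_d$ be the space of Boolean functions of $y$ of polynomial degree at most $d$. The space $\mathcal P=\mathcal P_{m-1}$ consists of the functions that take the value $1$ an even number of times. Hence

$$
A_{e_n}=\{t_F:F\in\mathcal P\},\qquad t_F(y,z)=(y,z+F(y)).
$$

The characters of this group correspond to the linear functionals $\chi:\mathcal P\to\mathbb F_2$. For $\chi\ne0$, define

$$
\deg\chi=\min\{d:\chi\text{ does not vanish identically on }\mathcal P_d\}\in\{0,\dots,m-1\}.
$$

Choose $u\in\mathbb F_2^m$ uniformly. Then choose $a,b$ independently and uniformly in the space $u^\perp$ of linear forms that vanish at $u$, and put

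$$
\pi(y)=y+a(y)b(y)\,u .
$$

This map is an involution. It acts on functionals by $\chi^\pi(F)=\chi(F\circ\pi)$. The next lemma says that it tends to lower their degree.

**Lemma 3.2.** *If $\deg\chi=d\ge3$, then*

$$
\mathbb P(\deg\chi^\pi=d-1)\ge q_d:=(1-2^{d-m})(1-2^{-d})(1-2^{1-d}).
$$

*Proof.* For linear forms $a_1,\dots,a_d$, put $\omega(a_1,\dots,a_d)=\chi(a_1\cdots a_d)$. This is multilinear. It is alternating because $a_i^2=a_i$ and $\chi$ vanishes on $\mathcal P_{d-1}$. It is nonzero because $\deg\chi=d$. We regard $\omega$ as an element of $\bigwedge^d\mathbb F_2^m$.

With $\partial_uF(y)=F(y+u)+F(y)$, we have

$$
F\circ\pi=F+ab\,\partial_uF .
$$

Composition with $\pi$ therefore raises the degree by at most one, and $\chi^\pi$ vanishes on $\mathcal P_{d-2}$.

Suppose that $u\ne0$. Take a linear form $a_0$ with $a_0(u)=1$, and take $a_3,\dots,a_d\in u^\perp$. The function $F=a_0a_3\cdots a_d$ lies in $\mathcal P_{d-1}$, and $\partial_uF=a_3\cdots a_d$. Hence

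$$
\chi^\pi(F)=\omega(a,b,a_3,\dots,a_d).
$$

It follows that $\deg\chi^\pi=d-1$ whenever $u\ne0$ and $\omega(a,b,\cdot,\dots,\cdot)$ is nonzero on $u^\perp$.

For $u\ne0$, the restriction of $\omega$ to $u^\perp$ vanishes exactly when $u\wedge\omega=0$. The solutions $u$ of this equation form a subspace of dimension at most $d$. Indeed, if we extend a basis of this subspace to a basis of $\mathbb F_2^m$, then every monomial of $\omega$ must contain all the vectors of the first basis. So, with probability at least $1-2^{d-m}$, we have $u\ne0$ and the restriction is nonzero.

If $\omega'$ is a nonzero alternating $j$-form, then the linear map $a\mapsto\omega'(a,\cdot,\dots,\cdot)$ has rank at least $j$. In fact, it is injective on the span of any $j$ vectors on which $\omega'$ equals $1$. Its value at a uniform $a$ is thus nonzero with probability at least $1-2^{-j}$. Apply this on $u^\perp$, first to $a$ with $j=d$ and then to $b$ with $j=d-1$. ∎

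*Proof of Theorem 2.* Every $A_v$ is conjugate to $A_{e_n}$ by a linear map. By (2.1) and Lemma 3.1, it suffices to treat $v=e_n$. Decompose

$$
f=\sum_\chi f_\chi,\qquad\rho(t_F)f_\chi=(-1)^{\chi(F)}f_\chi,
$$

and put

$$
\phi(\chi)=\|f_\chi\|,\qquad s_d^2=\sum_{\deg\chi=d}\phi(\chi)^2 .
$$

Then $\|D_{A_{e_n}}f\|^2=\sum_{d=0}^{m-1}s_d^2$.

We start with the low degrees. Let $\ell,\ell'$ be independent uniform affine functions of $y$. Their product lies in $\mathcal P$, because $m\ge3$. If their linear parts are linearly independent, then $t_{\ell\ell'}$ is an affine conjugate of the Toffoli gate. Otherwise it is affine. If $\deg\chi\le2$, then $(\ell,\ell')\mapsto\chi(\ell\ell')$ is a nonzero bilinear form, so it equals $1$ with probability at least $1/4$. By (3.2),

$$
s_0^2+s_1^2+s_2^2\le4\sum_\chi\mathbb P\big(\chi(\ell\ell')=1\big)\phi(\chi)^2=\mathbb E\,\delta(t_{\ell\ell'})^2\le C\eta^2.\tag{3.3}
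$$

For the higher degrees, put $g_\pi(y,z)=(\pi(y),z)$. If $u\ne0$ and $a,b$ are linearly independent, this is a linear conjugate of the Toffoli gate. Otherwise it is linear. Since $g_\pi t_Fg_\pi=t_{F\circ\pi}$, the operator $\rho(g_\pi)$ maps the eigenspace of $\chi$ onto that of $\chi^\pi$. Using (3.2) again,

$$
\mathbb E\sum_\chi\big(\phi(\chi)-\phi(\chi^\pi)\big)^2\le\mathbb E\,\delta(g_\pi)^2\le C\eta^2.\tag{3.4}
$$

Give the pairs $(\chi,\pi)$ the product of counting measure and the law of $\pi$. For $3\le d\le m-1$, let

$$
R_d=\{(\chi,\pi):\deg\chi=d,\ \deg\chi^\pi=d-1\},
$$

and let $r_d$ be the norm of $\phi(\chi)-\phi(\chi^\pi)$ in $L^2(R_d)$. The sets $R_d$ are disjoint, so (3.4) gives $\sum_dr_d^2\le C\eta^2$. By Lemma 3.2,

$$
\int_{R_d}\phi(\chi)^2\ge q_ds_d^2 .
$$

The map $(\chi,\pi)\mapsto(\chi^\pi,\pi)$ is a measure-preserving involution. Hence, with the convention $q_2=0$, Lemma 3.2 also gives

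$$
\int_{R_d}\phi(\chi^\pi)^2=\sum_{\deg\psi=d-1}\phi(\psi)^2\,\mathbb P(\deg\psi^\pi=d)\le(1-q_{d-1})s_{d-1}^2 .
$$

The triangle inequality in $L^2(R_d)$ now yields

$$
\sqrt{q_d}\,s_d\le\sqrt{1-q_{d-1}}\,s_{d-1}+r_d .
$$

For $3\le d\le m-1$ we have $q_d\ge\frac12\cdot\frac78\cdot\frac34>\frac14$. For $4\le d\le m-2$ we have $q_d\ge\frac34\cdot\frac{15}{16}\cdot\frac78>\frac35$. Therefore

$$
s_d\le2s_{d-1}+2r_d\qquad(3\le d\le m-1),\tag{3.5}
$$

$$
s_d\le\sqrt{2/3}\,s_{d-1}+2r_d\qquad(5\le d\le m-2).\tag{3.6}
$$

By (3.3) and (3.5), $s_d\le C\eta$ for $d\le4$. Put $\Sigma=(\sum_{5\le d\le m-2}s_d^2)^{1/2}$. When this sum is not empty, (3.6) and Minkowski's inequality give

$$
\Sigma\le\sqrt{2/3}\,(s_4+\Sigma)+C\eta,
$$

so $\Sigma\le C\eta$. One more use of (3.5) bounds $s_{m-1}$. Thus $\sum_ds_d^2\le C\eta^2$. ∎

## 4. Spectral gap for the long-range model

*Proof of Theorem 3.* We first check that the groups $A_v$ generate $G$. Take three distinct points $x$, $x+u$, $x+v$. Since $2^n\ge16$, we can choose pairs $\{y,y+u\}$ and $\{z,z+v\}$ that avoid these points and each other. The permutations

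$$
g=(x,\ x+u)(y,\ y+u)\in A_u,\qquad h=(x,\ x+v)(z,\ z+v)\in A_v
$$

are such that $(gh)^2$ is a $3$-cycle on the given points. So the generated group contains all $3$-cycles and equals $G$.

Put $H=\sum_{v\ne0}D_{A_v}$. Its kernel consists of the $G$-invariant vectors. Since $G$ is finite, $\lambda_{\rm LR}(n)>0$.

Now let $n\ge6$ and $N=2^n-1$. Call a set $\tau=\{u,v,u+v\}$ of three nonzero vectors a triangle, and put $H_\tau=\sum_{x\in\tau}D_{A_x}$. Two distinct nonzero vectors lie in exactly one triangle, and each nonzero vector lies in $r=(N-1)/2$ triangles. Expanding the squares gives

$$
H^2=\sum_\tau H_\tau^2-(r-1)H .
$$

By Lemma 2.1, $H_\tau^2\ge\frac32H_\tau$. Therefore

$$
H^2\ge\Big(\frac{3r}2-(r-1)\Big)H=\frac{N+3}4\,H .
$$

Every nonzero eigenvalue of $H/N$ is thus larger than $1/4$. ∎

## 5. Examples

We apply Theorem 1 to two kinds of circuits that are built in parallel layers.

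### 5.1. Brickwork circuits

Consider a family of triples which covers $[n]$ and is connected. Suppose that it is divided into $\ell$ layers, each consisting of disjoint triples. A *sweep* applies the layers in a fixed order, with an independent uniform gate on each triple. Its averaging operator is the ordered product $Q=\prod_SE_S$.

We use the detectability lemma in the form given by Anshu, Arad and Vidick [1]. Let $D_1,\dots,D_r$ be orthogonal projections, each of which commutes with all but at most $\gamma$ of the others. Then $f'=\prod_i(1-D_i)f$ satisfies

$$
\sum_i\|D_if'\|^2\le\gamma^2\big(\|f\|^2-\|f'\|^2\big).
$$

Here we may take $\gamma=3\ell$. Since the family is connected, its minimum cut with unit rates is at least $1$. Theorem 1 therefore gives

$$
\|Qf\|^2\le(1+c/\ell^2)^{-1}\|f\|^2\qquad\text{whenever }E_Gf=0.\tag{5.1}
$$

This covers brickwork circuits in every fixed dimension. On the line, we take the triples $\{i,i+1,i+2\}$ and form three layers according to $i\bmod3$.

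**Corollary 5.1.** *For $k\le2^n-2$ and $\varepsilon\le1$, the brickwork circuit on the line is $\varepsilon$-approximately $k$-wise independent after $C(nk+\log\varepsilon^{-1})$ sweeps. If $2\le k\le2^{n/2}$, at least $c\,nk$ sweeps are necessary. In particular, for such $k$ and for $2^{-nk}\le\varepsilon\le1$, the required depth is of exact order $nk$.*

*Proof.* The upper bound follows from (5.1) and (1.3).

For the lower bound, let $j=\lfloor n/2\rfloor$, and take $k$ distinct inputs that agree on the first $j$ wires. Under a uniform permutation, their images agree on these wires with probability at most $2^{-j(k-1)}$. In $L$ sweeps, at most $2L$ gates cross the cut after wire $j$. With probability at least $(8!)^{-2L}$, all of them are the identity, and then the images do agree on the first $j$ wires. Hence

$$
(8!)^{-2L}\le2\cdot2^{-j(k-1)},
$$

which forces $L\ge c\,nk$. ∎

### 5.2. Substitution–permutation networks

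In a cipher such as AES, the gates are fixed and only the round keys are random. Liu, Tessaro and Vaikuntanathan [18] proved pairwise independence for such networks with independent keys, and raised the question of higher $k$. The subsequent work [17] treats random S-boxes, and a variant of AES from which many mixing layers are removed. We keep a fixed S-box and all the mixing layers.

Let $q=2^b\ge16$ and $2\le s\le q-2$. The state is a vector of $p$ words in $\mathbb F_q$, so that $n=bp$. The positions of the words are partitioned into columns of size $s$. One round is the map

$$
x\mapsto P(x+K),\qquad P=\hat M\,\Pi\,\hat\sigma .
$$

Here the key $K$ is uniform and independent from round to round. The map $\hat\sigma$ applies a fixed permutation $\sigma$ of $\mathbb F_q$ to every word, $\Pi$ permutes the positions, and $\hat M$ applies a matrix $M\in GL_s(\mathbb F_q)$ to every column. Each of these maps is an even permutation of $\Omega$.

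Let $T_q$ be the translation group of $\mathbb F_q$. We assume:

- **(a)** $T_q$ and $\sigma^{-1}T_q\sigma$ generate $\mathrm{Alt}(\mathbb F_q)$.
- **(b)** No entry of $M$ is zero.
- **(c)** The columns and their preimages under $\Pi$ form a connected family of sets.

The first lemma verifies (a) for the AES S-box. The identity in its proof is of the type used by Carlitz [6].

**Lemma 5.1.** *Condition (a) holds if $\sigma$ is the inversion $\iota(x)=x^{q-2}$ followed by an invertible $\mathbb F_2$-affine map.*

*Proof.* Affine maps normalize $T_q$, so we may take $\sigma=\iota$. Let $\Gamma=\langle T_q,\iota\rangle$, and write $\tau_a(x)=x+a$ and $\iota_a(x)=a^2\iota(x)$. For $a\ne0$, direct evaluation gives

$$
\tau_a\,\iota\,\tau_{1/a}\,\iota\,\tau_a=\iota_a\circ(0,\ a).\tag{5.2}
$$

Say that $x\sim y$ if $x=y$ or the transposition $(x,\ y)$ lies in $\Gamma$. This equivalence relation is $\Gamma$-invariant, so its classes are the cosets of an additive subgroup $W$.

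By (5.2) with $a=1$, we have $1\in W$. Applying $\iota$ to $x\sim x+1$ shows that $1/(x^2+x)\in W$ for all $x\notin\{0,1\}$. Hence $|W|\ge q/2$.

For nonzero $a\in W$, (5.2) shows that $\iota_a\in\Gamma$. So $\Gamma$ contains $\iota_a\iota$, which is multiplication by $a^2$. This map fixes $0$ and therefore preserves $W$. The subfield $\{t:tW\subset W\}$ then has at least $q/2>\sqrt q$ elements, so it is $\mathbb F_q$. Thus $W=\mathbb F_q$ and $\Gamma=\mathrm{Sym}(\mathbb F_q)$.

The group $\langle T_q,\iota T_q\iota\rangle$ has index at most two in $\Gamma$ and consists of even permutations. It is therefore $\mathrm{Alt}(\mathbb F_q)$. ∎

**Lemma 5.2.** *Let $B_s=\mathrm{Alt}(\mathbb F_q)^s$. Under (b), the groups $B_s$ and $M^{-1}B_sM$ generate $\mathrm{Alt}(\mathbb F_q^s)$. So do $B_s$ and $MB_sM^{-1}$.*

*Proof.* The $B_s$-orbit of a pair $(x,y)$ of distinct points is determined by the support of $x-y$. The group $M^{-1}B_sM$ is transitive on the pairs for which $M(x-y)$ has full support.

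Every nonempty set of coordinates is the support of some $z$ such that $Mz$ has full support. To see this, set all but one of these coordinates equal to $1$. By (b), the remaining one has to avoid at most $s+1<q$ values. It follows that the generated group is $2$-transitive.

By Bochert's theorem [24, Theorem 15.1], if a $2$-transitive group of degree $N$ does not contain the alternating group, then each of its nonidentity elements moves at least $(N-2\sqrt N)/3$ points. Here $N=q^s\ge256$, so this bound is at least $7N/24$. But a $3$-cycle in one coordinate moves only $3N/q\le3N/16$ points. Since all the generators are even, the first claim follows. Conjugation by $M$ gives the second. ∎

**Corollary 5.2.** *Under (a)–(c), the network is $\varepsilon$-approximately $k$-wise independent after*

$$
C(q,s)\,(nk+\log\varepsilon^{-1})
$$

*rounds, for all $k\le2^n-2$ and $\varepsilon\le1$. The constant does not depend on the number of words or on $\Pi$.*

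*Proof.* In this proof, constants may depend on $q$ and $s$. We use the following observation twice. Suppose that $K_i$ and $K_i'$ generate a group $\Gamma_i$ of order at most $R$, for each $i$. Then every element of $\prod_i\Gamma_i$ is a product of at most $2R$ elements of $\prod_iK_i$ and $\prod_iK_i'$. This is seen by writing all the coordinates as alternating words of the same length.

Let $T$ be the translation group of $\Omega$, and put $T_j=P^{-j}TP^j$. The averaging operator of four rounds is

$$
V=(\rho(P)E_T)^4=\rho(P)^4E_{T_3}E_{T_2}E_{T_1}E_{T_0}.
$$

Take $f$ with $E_Gf=0$, and put $\eta^2=\|f\|^2-\|Vf\|^2$. The squared lengths of the four successive changes made by the projections add up to $\eta^2$. Hence $\|D_{T_j}f\|\le2\eta$ for $0\le j\le3$. Let $\tilde f=\rho(P)f$, and define $\delta$ using $\tilde f$. Then $\delta\le4\eta$ on each of $T_{-1},T_0,T_1,T_2$.

Put $B=\mathrm{Alt}(\mathbb F_q)^p$. We have $T_1=\hat\sigma^{-1}T\hat\sigma$. By (a) and the observation, every element of $B$ is a bounded product of elements of $T_0$ and $T_1$. Conjugating this statement by $P^{\pm1}$, we obtain $\delta\le C\eta$ on

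$$
B,\qquad PBP^{-1}=\hat MB\hat M^{-1},\qquad P^{-1}BP=(\Pi\hat\sigma)^{-1}\hat M^{-1}B\hat M(\Pi\hat\sigma).
$$

Note that $\Pi\hat\sigma$ normalizes $B$. By Lemma 5.2 and the observation, $\delta\le C\eta$ on

$$
L_1=\prod_J\mathrm{Alt}(\mathbb F_q^J)\qquad\text{and}\qquad L_2=\prod_J\mathrm{Alt}(\mathbb F_q^{\Pi^{-1}J}),
$$

where $J$ runs over the columns.

Order the bits in each set $J$ and in each set $\Pi^{-1}J$, and take all triples of consecutive bits. By (c), these triples form a connected family. They can be divided into six layers, and the gate group of each layer lies in $L_1$ or $L_2$. If $Q$ is the corresponding sweep operator, telescoping over the layers gives $\|\tilde f-Q\tilde f\|\le C\eta$. On the other hand, (5.1) gives $\|\tilde f-Q\tilde f\|\ge c\|f\|$.

Thus $\|Vf\|^2\le(1-c)\|f\|^2$, and (1.3) completes the proof. ∎

Conditions (a)–(c) hold for the AES round function widened to any number of columns, with $q=256$ and $s=4$. The corollary describes how the number of rounds scales with $n$ and $k$. Its constant is far too large to say anything about the ten rounds used in practice.

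## Appendix: Spectral gap for the three-site system

We prove Lemma 2.1. Let $\tau=\{u,v,u+v\}$. The plane $\tau\cup\{0\}$ has $r=2^{n-2}\ge16$ cosets. On each coset, the three directions in $\tau$ give the three perfect matchings of four points.

Let $\Gamma=\mathrm{Sym}(4)^r$ be the group of permutations that preserve every coset. The groups $A_x$, $x\in\tau$, lie in $\Gamma\cap G$. Every irreducible representation of $\Gamma\cap G$ occurs in the restriction of an irreducible representation of $\Gamma$. It therefore suffices to consider a tensor product $V_1\otimes\dots\otimes V_r$ of irreducible representations of $\mathrm{Sym}(4)$. In each such product, we show that $\sum_{x\in\tau}E_{A_x}$ either equals $3$ or has norm at most $3/2$.

On $V_i$, let $P_x^i$ be the projection onto the vectors fixed by both transpositions of the matching $x$. Let $N_x^i$ be the projection onto the vectors negated by both. The group $A_x$ is the kernel of the sign character on the group generated by all these transpositions, so

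$$
E_{A_x}=\bigotimes_iP_x^i+\bigotimes_iN_x^i.\tag{A.1}
$$

In the standard representation, the three $P_x$ project onto the orthogonal vectors $(1,1,-1,-1)$, $(1,-1,1,-1)$ and $(1,-1,-1,1)$, and $N_x=0$. Tensoring with the sign exchanges $P_x$ and $N_x$.

In the two-dimensional representation, the two transpositions of a matching act as the same reflection. The three mirrors meet at angles of $60^\circ$. The operator $P_x$ projects onto a mirror, and $N_x$ onto its normal. We obtain the following table.

| Representation | $\sum_{x\in\tau}P_x$ | $\sum_{x\in\tau}N_x$ |
|---|---|---|
| trivial | $3$ | $0$ |
| standard | $1$ | $0$ |
| two-dimensional | $3/2$ | $3/2$ |
| standard $\otimes$ sign | $0$ | $1$ |
| sign | $0$ | $3$ |

*Case 1: some factor is trivial or standard.* The second term in (A.1) vanishes for every $x$. If all factors are trivial, then $\sum_xE_{A_x}=3$. Otherwise choose a nontrivial factor $V_i$. Then $E_{A_x}\le P_x^i\otimes1$, and the table gives $\sum_xE_{A_x}\le3/2$.

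*Case 2: some factor is the sign or standard $\otimes$ sign.* The same argument applies, with $N$ in place of $P$.

*Case 3: all factors are two-dimensional.* By (A.1), $\sum_xE_{A_x}$ is a sum of six projections of rank one. Its norm equals that of the Gram matrix of the six corresponding unit vectors. In each row of this matrix, the off-diagonal entries have absolute values

$$
0,\quad2^{-r},\quad2^{-r},\quad(\sqrt3/2)^r,\quad(\sqrt3/2)^r .
$$

Since $r\ge16$, the norm is at most $1+2^{-15}+2(3/4)^8<3/2$.

In every case, $\sum_{x\in\tau}D_{A_x}=3-\sum_{x\in\tau}E_{A_x}$ is either zero or at least $3/2$. ∎
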